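\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\bn}{\mathbf n}
\newcommand{\bl}{\mathbf l}
\newcommand{\Rad}{\mathrm{Rad}}

\begin{document}

\title[Multiparameter Hardy spaces]{Multiparameter Hardy spaces with values in UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a UMD Banach space. We prove that the maximal function and the randomized square function of an $X$-valued martingale with any finite number of parameters have comparable expectations. The filtrations need only commute, and $X$ need not have property $(\alpha)$. For regular filtrations the comparison also holds in $L^q$ for $0<q<1$. The proof uses a majorant that dominates its own decoupled differences, together with a description of Rademacher norms by diagonal $\ell^p$ seminorms. As an application, we extend the Gundy--Stein characterization of $H^1$ on the polydisc by conjugate functions to all UMD spaces.
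\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $(\Omega,\cF,\PP)$ carry $d$ filtrations $(\cF^s_k)_{k=0}^N$, $1\le s\le d$, with conditional expectations $E^s_k$. We assume throughout that they \emph{commute}:
\[
E^s_kE^t_l=E^t_lE^s_k,\qquad s\ne t.
\]
For $d=2$ this is condition (F4) of Cairoli and Walsh~\cite{CW}. The filtrations are \emph{$R$-regular} if $E^s_kv\le RE^s_{k-1}v$ for all $v\ge0$, all $s$ and all $k\ge1$. For example, the canonical filtrations on a product of Vilenkin groups commute, and they are regular with $R$ independent of $N$ exactly when the groups are bounded.

Put $E^s_{-1}=0$ and $\Delta^s_k=E^s_k-E^s_{k-1}$. For $\bn\in\{0,\dots,N\}^d$ let
\[
E_{\bn}=E^1_{n_1}\cdots E^d_{n_d},\qquad
\Delta_{\bn}=\Delta^1_{n_1}\cdots\Delta^d_{n_d}.
\]
Let $X$ be a Banach space and $f\in L^1(\Omega;X)$. For signs $\theta=(\theta^s_k)$ we write
\[
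f_{\bn}=E_{\bn}f,\qquad
T_\theta f=\sum_{\bn}\theta^1_{n_1}\cdots\theta^d_{n_d}\Delta_{\bn}f.
\]
The maximal function and the square function of $f$ are
\[
f^*=\max_{\bn}\|f_{\bn}\|,\qquad
Sf=\bigl(\E_\varepsilon\|T_\varepsilon f\|^2\bigr)^{1/2},
\]
where the $\varepsilon^s_k$ are independent random signs. If $X=\mathbb C$, then $Sf=(\sum_{\bn}|\Delta_{\bn}f|^2)^{1/2}$.

For $1<q<\infty$ and UMD spaces $X$, the equivalence $\|f^*\|_q\simeq\|Sf\|_q$ follows by applying one-parameter inequalities in one direction after another; the scalar case goes back to Cairoli~\cite{Cairoli} and M\'etraux~\cite{Metraux}. For $q=d=1$ the equivalence is the inequality of Davis~\cite{Davis}, which holds in UMD spaces by the work of Burkholder~\cite{Burkholder}. It cannot be iterated, since a supremum over the remaining parameters produces an $\ell^\infty$-valued martingale.

The results we know for $q=1$ and $d\ge2$ are scalar. Brossard~\cite{Brossard} proved the equivalence for regular two-parameter filtrations; see also the book of Weisz~\cite{Weisz}. Rey~\cite{Rey} estimated the square function by the maximal function for regular filtrations with any number of parameters. Rzeszut~\cite{Rz1,Rz2} proved $\E f^*\lesssim\E Sf$ for all (F4) filtrations, and recorded the two-sided inequality as a conjecture. We consider the question in its Banach space form.

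\begin{problem}\label{problem}
Let $X$ be a $\operatorname{UMD}$ space and $d\ge2$. Is
\[
\E f^*\simeq\E Sf
\]
for all commuting filtrations, with constants depending only on $d$ and $X$?
\end{problem}

To our knowledge, this was unknown for general UMD spaces even for two-parameter dyadic martingales. The scalar estimates of $Sf$ rest on an expansion of $|f|^2$, which has no counterpart in $X$. Moreover, multiparameter arguments in Banach spaces commonly require Pisier's property $(\alpha)$, which the Schatten classes $S^r$, $r\ne2$, do not have.

\subsection{The first main result and proof strategy}
The UMD property alone is enough.

\begin{theorem}\label{thm:main}
Let $X$ be a $\operatorname{UMD}$ space and $d\ge1$. For all commuting filtrations and all $f\in L^1(\Omega;X)$,
\begin{equation}\label{eq:main}
\E(f^*)^q\simeq\E(Sf)^q\simeq\max_\theta\E\|T_\theta f\|^q
\end{equation}
holds for $q=1$, with constants depending only on $d$ and $X$. If the filtrations are $R$-regular, then \eqref{eq:main} also holds for $0<q<1$, with constants depending only on $d$, $X$, $q$ and $R$.
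\end{theorem}

The constants do not depend on $N$, so the first equivalence passes to infinite martingales by monotone convergence.

To state a consequence, suppose that $\Omega=\prod_{s=1}^d\prod_{k=1}^N\Omega_{s,k}$ is a product of probability spaces. Let $\cF^s_k$ be generated by $x^s_1,\dots,x^s_k$ and by all $x^t_l$ with $t\ne s$. Let $y$ be an independent copy of $x$. We obtain $\widetilde\Delta_{\bn}f(x,y)$ from $\Delta_{\bn}f(x)$ by replacing $x^s_{n_s}$ with $y^s_{n_s}$, for every $s$ with $n_s\ge1$.

\begin{cor}\label{cor:main}
For a Banach space $X$ and $d\ge1$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $X$ is $\operatorname{UMD}$;
\item[\rm(ii)] $\E f^*\simeq\E Sf$, uniformly over all commuting filtrations;
\item[\rm(iii)] $\E(T_\theta f)^*\lesssim\E f^*$, uniformly over all commuting filtrations and all signs.
\end{enumerate}
If they hold, then on every product space as above
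\begin{equation}\label{eq:multidec}
\E f^*\simeq_{d,X}\E_x\E_y\Bigl\|\sum_{\bn}\widetilde\Delta_{\bn}f(x,y)\Bigr\|.
\end{equation}
\end{cor}

\begin{remark}
The case $X=\mathbb C$, $d=2$, $q=1$ of Theorem~\ref{thm:main} is the inequality conjectured in \cite{Rz2}; our concern here is the vector-valued statement. For $q<1$, regularity cannot be dropped even for scalar one-parameter martingales; see \cite{Weisz}. We do not determine the optimal constants.
\end{remark}

The main part of the proof is the bound $\E Sf\lesssim\E f^*$, which faces two obstacles.

The first is the lack of regularity, which also arises in the work of Chen and Hong~\cite{CH}. They bounded vector-valued partial sums on unbounded Vilenkin groups by replacing the last coordinate of each martingale difference with an independent copy. McConnell's decoupling inequality then leaves estimates which do not depend on the size of that coordinate. We work with a majorant of $f$. Lemma~\ref{lem:majorant} produces a function $u$, with $\|f_{\bn}\|\le u_{\bn}^2$ when $q=1$, which in every direction dominates the square function of its own decoupled differences. This property does the work of regularity.

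The second obstacle is present already for dyadic martingales. We take the Rademacher sum in the first direction and must control its supremum over all other directions. The weights needed for this vary from term to term of the sum, so they cannot be pulled out of the norm. Lemma~\ref{lem:diagonal} writes the Rademacher norm as a supremum of diagonal $\ell^p$ seminorms, with $p$ close to $1$. The scalar inequality of Proposition~\ref{prop:sampling} can then be applied to each term separately, and it removes the suprema one at a time. What remains is the one-parameter estimate of Proposition~\ref{prop:embedding}.

Several ingredients have classical sources. Testing a power of $f$ against a smooth function of an auxiliary martingale or harmonic function goes back to \cite{GS,Brossard,Merryfield}. The majorant is built by Rubio de Francia's iteration~\cite{RdF}. Lemma~\ref{lem:diagonal} is a dual form of a theorem of Maurey; Hyt\"onen and Veraar~\cite{HV} use cotype in a related way.

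\subsection{The second main result: conjugate functions on the polydisc}
Let $\T$ be the unit circle with normalized measure. We identify a function on $\T^d$ with its Poisson extension to the polydisc. For $|z|<1$ let $I_z=\{\zeta\in\T:|\zeta-z|<2(1-|z|)\}$, and define the nontangential maximal function by
\[
\cN f(\zeta)=\sup\bigl\{\|f(z)\|:\ \zeta_s\in I_{z_s}\text{ for }1\le s\le d\bigr\}.
\]
Let $H_s$ be the Fourier multiplier with symbol $-i\operatorname{sgn}n_s$, and let $H_A=\prod_{s\in A}H_s$.

The theorem of Burkholder, Gundy and Silverstein~\cite{BGS} describes $H^1$ of the disc in terms of $\cN$. Gundy and Stein~\cite{GS} extended it to two variables, and Blasco~\cite{Blasco} showed that the vector-valued theory in one variable holds precisely in UMD spaces. We obtain a common extension.

\begin{theorem}\label{thm:polydisc}
Let $X$ be a $\operatorname{UMD}$ space and $d\ge1$. Every $X$-valued trigonometric polynomial $f$ on $\T^d$ satisfies
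\begin{equation}\label{eq:polydisc}
\|\cN f\|_{L^1(\T^d)}\simeq_{d,X}\sum_{A\subseteq\{1,\dots,d\}}\|H_Af\|_{L^1(\T^d;X)}.
\end{equation}
Conversely, a Banach space in which \eqref{eq:polydisc} holds is $\operatorname{UMD}$.
\end{theorem}

\subsection{Notation}
Banach spaces are complex, and $\sigma$-algebras are complete. The $s$-th unit vector of $\mathbb Z^d$ is $e_s$, and multi-indices are ordered coordinatewise. For a finite sequence in $X$ we put
\[
\|(x_k)_k\|_{\Rad}=\Bigl(\E_\varepsilon\Bigl\|\sum_k\varepsilon_kx_k\Bigr\|^2\Bigr)^{1/2}.
\]
For a one-parameter martingale $g$ we write $\Delta_kg=g_k-g_{k-1}$, with $g_{-1}=0$, and $g^*=\max_k\|g_k\|$.

In Sections~\ref{sec:prelim}--\ref{sec:key}, either $q=1$, or $0<q<1$ and all filtrations are $R$-regular. Implicit constants may depend on $d$, $X$, $q$, and on $R$ if $q<1$. We set $\gamma=2/q$, and we let $\Lambda=1$ if $q=1$ and $\Lambda=R^{\gamma-2}$ otherwise.

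\section{Preliminaries}\label{sec:prelim}

\subsection{Commuting filtrations}
The operator $E_{\bn}$ is the conditional expectation onto $\cF_{\bn}=\bigcap_s\cF^s_{n_s}$. An array $(a_{\bn})$ is \emph{adapted} if each $a_{\bn}$ is $\cF_{\bn}$-measurable, and we write $a^*=\max_{\bn}|a_{\bn}|$. We use two simple facts repeatedly.
\begin{itemize}
\item If $Y$ is $\cF_{\mathbf m}$-measurable and $\bn$ differs from $\mathbf m$ only in the $s$-th entry, then $E_{\bn}Y=E^s_{n_s}Y$.
\item If $Y$ is $\cF_{\bn}$-measurable and $Y\le v$, then $Y\le v_{\bn}$.
\end{itemize}
Iteration of Doob's inequality gives Cairoli's inequality
\begin{equation}\label{eq:doob}
\|v^*\|_p\le(p')^d\|v\|_p,\qquad 1<p<\infty.
\end{equation}
Under our convention on $q$, every integrable $u>0$ satisfies
\begin{equation}\label{eq:reg}
(u_{\bn}/u_{\bn-e_s})^{\gamma-2}\le\Lambda,\qquad n_s\ge1.
\end{equation}
For $q=1$ this is trivial, because $\gamma=2$.

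\subsection{UMD spaces and decoupling}
A Banach space $X$ is UMD if one-parameter martingale transforms by signs are uniformly bounded on $L^2(\Omega;X)$. In that case $X^*$ and $L^2(\Omega_\varepsilon;X)$ are UMD, and $X$ is $K$-convex and has finite cotype. For these facts, the contraction principle and the Kahane--Khintchine inequalities, see \cite{HNVW1,HNVW2}.

Two adapted sequences are \emph{tangent} if, for each $k\ge1$, their $k$-th terms have the same conditional law given the $(k-1)$-st $\sigma$-algebra. We need the following one-parameter results.

\begin{theorem}\label{thm:one}
Let $X$ be $\operatorname{UMD}$, and let $g,h$ be finite $X$-valued martingales for the same filtration.
\begin{enumerate}
\item[\rm(i)] If $g_0=h_0$ and the difference sequences are tangent, then $\E g^*\simeq_X\E h^*$.
\item[\rm(ii)] One has $\E g^*\simeq_X\E\|(\Delta_kg)_k\|_{\Rad}$.
\end{enumerate}
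Conversely, if in a Banach space $\E h^*\lesssim\E g^*$ whenever $h$ is a transform of $g$ by signs, then the space is $\operatorname{UMD}$.
\end{theorem}

Part (i) is the decoupling inequality of McConnell~\cite{McConnell} and Hitczenko; see \cite{Yar} for this maximal form. For (ii) and the converse, see \cite{Burkholder} and \cite[Chapter~5]{Pisier}.

\subsection{Rademacher norms and diagonal seminorms}

\begin{lemma}\label{lem:diagonal}
Let $X$ be $\operatorname{UMD}$. There is $p_0\in(1,2]$ with the following property. For $1<p<p_0$ there is $c=c(p,X)>0$ such that, for every $N$ and every separable subspace $X_0\subseteq X$, some countable set $\Xi\subset(X^*)^{N+1}$ satisfies
\begin{equation}\label{eq:diagonal}
c\|x\|_{\Rad}\le\sup_{\xi\in\Xi}\Bigl(\sum_{k=0}^N|\xi_k(x_k)|^p\Bigr)^{1/p}\le\|x\|_{\Rad},
\qquad x\in X_0^{N+1}.
\end{equation}
\end{lemma}

\begin{proof}
The space $Z=L^2(\Omega_\varepsilon;X^*)$ has some cotype $r\in[2,\infty)$. Put $p_0=r'$, so that $p'>r$.

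Fix $x\in X^{N+1}$. By $K$-convexity there are $x_k^*\in X^*$ with
\[
\|(x_k^*)_k\|_{\Rad}\le1,\qquad \Bigl|\sum_kx_k^*(x_k)\Bigr|\ge c_0\|x\|_{\Rad}.
\]
The operator $a\mapsto\sum_k\varepsilon_ka_kx_k^*$ from $\ell^\infty_{N+1}$ to $Z$ has norm at most $2$. By Maurey's theorem \cite[Theorem~11.14]{DJT}, operators from a $C(K)$-space into $Z$ are $p'$-summing, with summing norm bounded by a fixed multiple of the operator norm. Pietsch's domination theorem therefore gives a probability vector $(\pi_k)$ such that
\[
\|(a_kx_k^*)_k\|_{\Rad}\le C\Bigl(\sum_k\pi_k|a_k|^{p'}\Bigr)^{1/p'},\qquad a\in\mathbb C^{N+1},
\]
where $C=C(p,X)$. In particular $x_k^*=0$ if $\pi_k=0$.

Put $\xi_k=C^{-1}\pi_k^{-1/p'}x_k^*$, with $\xi_k=0$ if $\pi_k=0$. For $y\in X^{N+1}$ and $b\in\mathbb C^{N+1}$,
\[
\Bigl|\sum_kb_k\xi_k(y_k)\Bigr|\le\|y\|_{\Rad}\|(b_k\xi_k)_k\|_{\Rad}\le\|y\|_{\Rad}\|b\|_{p'}.
\]
Hence $\|(\xi_k(y_k))_k\|_p\le\|y\|_{\Rad}$ for all $y$. On the other hand, H\"older's inequality gives
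\[
c_0\|x\|_{\Rad}\le C\sum_k\pi_k^{1/p'}|\xi_k(x_k)|\le C\|(\xi_k(x_k))_k\|_p.
\]
Let $\Xi$ contain one such $\xi$ for each $x$ in a countable dense subset of $X_0^{N+1}$. Then \eqref{eq:diagonal} follows by continuity.
\end{proof}

\section{From an estimate in one direction to the Davis inequality}\label{sec:reduction}

In this section we state the key estimate and deduce Theorem~\ref{thm:main} from it.

\subsection{The key estimate}
Write $\bn=(k,\bl)$ with $\bl=(n_2,\dots,n_d)$, and put $f_{-1,\bl}=0$.

\begin{theorem}\label{thm:key}
If $X$ is $\operatorname{UMD}$, then every $f\in L^1(\Omega;X)$ satisfies
\[
\E\max_{\bl}\bigl\|(f_{k,\bl}-f_{k-1,\bl})_k\bigr\|_{\Rad}^q\lesssim\E(f^*)^q.
\]
\end{theorem}

For $d=1$ the maximum is absent. The proof occupies Sections~\ref{sec:estimates} and~\ref{sec:key}.

\subsection{A maximal inequality in arbitrary Banach spaces}
For the opposite bound we need a one-parameter inequality that is valid in $\ell^\infty(X)$.

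\begin{lemma}\label{lem:distribution}
Let $(g_k)_{k=0}^N$ be a martingale with values in a Banach space $Y$, with $g_0=0$. Let $(V_k)$ be nonnegative, adapted and nondecreasing, with $\|(\Delta_jg)_{j\le k}\|_{\Rad}\le V_{k-1}$ for $k\ge1$. Then, for $t>0$,
\begin{equation}\label{eq:distribution}
\PP(g^*>t)\le\tfrac43\,\PP(V_N>t/4)+\tfrac43\,\PP(\|g_N\|>t/2).
\end{equation}
If $Y$ is $\operatorname{UMD}$, then also
\begin{equation}\label{eq:lenglart}
\PP(g^*>t)\le\PP(V_N>t)+C_Yt^{-1}\E\min(V_N,t).
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau=\inf\{k:\|g_k\|>t\}$. On $\{\tau\le N\}$ choose a unit functional $\xi$ from a countable norming set, measurably at time $\tau$, so that $|\xi(g_\tau)|>t$. Put
\[
h=\sum_{k=1}^N\mathbf 1_{\{\tau<k,\ V_{k-1}\le t/4\}}\,\xi(\Delta_kg).
\]
The summands are scalar martingale differences. The sum of their squared moduli is at most $t^2/16$, and it vanishes on $\{\tau=\infty\}$. Hence $\E|h|^2\le(t^2/16)\PP(g^*>t)$.

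On the event $\{g^*>t,\ V_N\le t/4,\ \|g_N\|\le t/2\}$ we have $|h|=|\xi(g_N-g_\tau)|>t/2$. This event therefore has probability at most $\frac14\PP(g^*>t)$, which gives \eqref{eq:distribution}.

For \eqref{eq:lenglart}, consider the martingale with differences $\mathbf 1_{\{V_{k-1}\le t\}}\Delta_kg$. It agrees with $g$ on $\{V_N\le t\}$, and its differences have Rademacher norm at most $\min(V_N,t)$. Apply Theorem~\ref{thm:one}(ii) and Markov's inequality.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $g$ be a martingale with values in a Banach space $Y$, and let $W=\|(\Delta_kg)_k\|_{\Rad}$. Then
\begin{equation}\label{eq:lower}
\E(g^*)^q\lesssim\E\|g_N\|^q+\E W^q\lesssim\max_\theta\E\Bigl\|\sum_k\theta_k\Delta_kg\Bigr\|^q,
\end{equation}
with constants independent of $Y$. If $Y$ is $\operatorname{UMD}$, then $\E(g^*)^q\lesssim_Y\E W^q$.
\end{proposition}

\begin{proof}
The second inequality in \eqref{eq:lower} follows from the Kahane--Khintchine inequality. Let $(\cG_k)$ denote the filtration.

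Let $q=1$. We use Davis' decomposition. Put $D_k=\max_{j\le k}\|\Delta_jg\|\le W$ and $b_k=\Delta_kg\,\mathbf 1_{\{\|\Delta_kg\|>2D_{k-1}\}}$ for $k\ge1$. Define $g''$ by $g''_0=g_0$ and $\Delta_kg''=b_k-\E(b_k|\cG_{k-1})$, and let $g'=g-g''$. Since $\|b_k\|\le2(D_k-D_{k-1})$, we have
\[
\E\sum_k\|\Delta_kg''\|\le4\E W,\qquad\|\Delta_kg'\|\le4D_{k-1}.
\]
Lemma~\ref{lem:distribution} applies to $g'$ with $V_k=\|(\Delta_jg')_{j\le k}\|_{\Rad}+4D_k$. Here $\E V_N\le9\E W$ and $\E\|g'_N\|\le\E\|g_N\|+4\E W$. Integration of \eqref{eq:distribution} proves \eqref{eq:lower}. The last assertion is Theorem~\ref{thm:one}(ii).

Let $q<1$. Since $\|g_0\|\le W$, we may assume that $g_0=0$. Regularity gives $\|\Delta_kg\|^{q/2}\le R\,\E(W^{q/2}|\cG_{k-1})$. Thus Lemma~\ref{lem:distribution} applies to $g$ with
\[
V_k=\|(\Delta_jg)_{j\le k}\|_{\Rad}+\max_{j\le k}\bigl(R\,\E(W^{q/2}|\cG_j)\bigr)^{2/q}.
\]
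By Doob's inequality, $\E V_N^q\le(1+4R^2)\E W^q$. Both assertions follow on integrating \eqref{eq:distribution} and \eqref{eq:lenglart} against $t^{q-1}\,dt$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove the chain
\begin{equation}\label{eq:chain}
\E(Sf)^q\lesssim\E(f^*)^q\lesssim\max_\theta\E\|T_\theta f\|^q
\lesssim\E\,\E_\varepsilon\|T_\varepsilon f\|^q\le\E(Sf)^q.
\end{equation}
The last inequality is Jensen's. Write $T^s_\theta=\sum_k\theta^s_k\Delta^s_k$, so that $T_\theta=T^1_\theta\cdots T^d_\theta$.

We prove the first inequality by induction on $d$. For $d=1$ it is Theorem~\ref{thm:key}. For $d\ge2$, regard $F=T^1_\varepsilon f$ as a function with values in the UMD space $L^2(\Omega_\varepsilon;X)$. With respect to the last $d-1$ filtrations, $SF=Sf$, while $\E(F^*)^q\lesssim\E(f^*)^q$ by Theorem~\ref{thm:key}. The induction hypothesis applies to $F$.

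For the second inequality, apply \eqref{eq:lower} to the $\ell^\infty(X)$-valued martingale $k\mapsto(f_{k,\bl})_{\bl}$. This gives
\[
\E(f^*)^q\lesssim\max_{\theta^1}\E\max_{\bl}\|E^2_{n_2}\cdots E^d_{n_d}T^1_\theta f\|^q.
\]
Repeat the argument in directions $2,\dots,d$.

Finally, the last assertion of Proposition~\ref{prop:lower} and the Kahane--Khintchine inequality give
\[
\E\|T^s_\theta g\|^q\lesssim\E\,\E_\varepsilon\|T^s_\varepsilon g\|^q,\qquad g\in L^1(\Omega;X).
\]
Transforms in different directions commute. Applying this bound once in each direction proves the third inequality.
\end{proof}

\begin{remark}
The second inequality in \eqref{eq:chain} holds in every Banach space. In the scalar case, the passage from $f^*$ to $Sf$ above gives another proof of the theorem in \cite{Rz2}.
\end{remark}

\section{The decoupled majorant and two one-parameter estimates}\label{sec:estimates}

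From now until the end of Section~\ref{sec:key}, $X$ is UMD and $f\in L^1(\Omega;X)$ is fixed, with $\E f^*>0$.

\subsection{The decoupled majorant}
For a real function $v\in L^2$, $1\le s\le d$ and $1\le k\le N$, define
\[
D^s_kv=\max_{\bn:\,n_s=k}|v_{\bn}-v_{\bn-e_s}|,\qquad
\sigma_sv=\Bigl(\sum_{k=1}^NE^s_{k-1}(D^s_kv)^2\Bigr)^{1/2}.
\]
On a product space, $E^s_{k-1}(D^s_kv)^2$ is obtained by replacing $x^s_k$ with its independent copy $y^s_k$ and integrating in $y$. Thus $\sigma_sv$ is the $L^2(dy)$ norm of the square function of the decoupled sequence.

Since $D^s_kv\le(\Delta^s_kv)^*$, inequality \eqref{eq:doob} and orthogonality give
\begin{equation}\label{eq:sigma}
\|\sigma_sv\|_2^2=\sum_{k=1}^N\|D^s_kv\|_2^2\le4^d\|v\|_2^2.
\end{equation}

\begin{lemma}[Decoupled majorant]\label{lem:majorant}
Let $K=(d+1)2^{d+1}$. There is $u\in L^2$, bounded below by a positive constant, such that $\E u^2\le8\E(f^*)^q$ and
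\begin{equation}\label{eq:majorant}
\|f_{\bn}\|\le u_{\bn}^\gamma,\qquad u^*\le Ku,\qquad\sigma_su\le Ku\quad(1\le s\le d).
\end{equation}
\end{lemma}

\begin{proof}
The operator $\mathcal Av=v^*+\sum_s\sigma_sv$ is sublinear. By \eqref{eq:doob} and \eqref{eq:sigma}, its norm on $L^2$ is at most $K/2$. Put
\[
v=\bigl((f^*)^q+\E(f^*)^q\bigr)^{1/2},\qquad u=\sum_{j\ge0}K^{-j}\mathcal A^jv.
\]
Then $u\ge v$, $\|u\|_2\le2\|v\|_2$ and $\mathcal Au\le Ku$. The function $\|f_{\bn}\|^{1/\gamma}$ is $\cF_{\bn}$-measurable and at most $u$, so it is at most $u_{\bn}$.
\end{proof}

We fix this function $u$. Conditioning the last two bounds in \eqref{eq:majorant} gives
\begin{align}
u_{\mathbf m}&\le Ku_{\bn}&&(\mathbf m\le\bn),\label{eq:nodrop}\\
\Bigl(\sum_{j=1}^kE^1_{j-1}(u_{j,\bl}-u_{j-1,\bl})^2\Bigr)^{1/2}&\le Ku_{k-1,\bl}&&(1\le k\le N).\label{eq:predictable}
\end{align}
Indeed, the left side of \eqref{eq:predictable} is $\cF_{k-1,\bl}$-measurable and is at most $\sigma_1u$.

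\subsection{An embedding estimate in the first direction}
For a nonnegative adapted array $a$, put
\[
Q_{\bl}(a)=\Bigl\|\Bigl(a_{k,\bl}\,\frac{f_{k,\bl}-f_{k-1,\bl}}{u_{k,\bl}^\gamma}\Bigr)_k\Bigr\|_{\Rad}.
\]
This expression is subadditive in $a$, and it is monotone in $a$ by the contraction principle.

\begin{proposition}\label{prop:embedding}
For $1<p\le2$, every $\bl$ and every nonnegative adapted array $a$,
\[
\E Q_{\bl}(a)^p\lesssim\E\max_ka_{k,\bl}^p.
\]
\end{proposition}

\begin{proof}
We suppress $\bl$ and write $\cG_k=\cF_{k,\bl}$ and $b_k=(f_k-f_{k-1})/u_k^\gamma$. By \eqref{eq:majorant} and \eqref{eq:nodrop}, $\|b_k\|\le1+K^\gamma$.

\smallskip\noindent\textit{Step 1: A conditional tail bound.}
We claim that there is a constant $B\lesssim1$ such that
\begin{equation}\label{eq:tail}
\PP\bigl(\|(b_k)_{k>j}\|_{\Rad}>B\bigm|\cG_j\bigr)\le\tfrac18,\qquad0\le j\le N.
\end{equation}
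We may assume $j<N$. Let $\tau$ be the first $k>j$ with $u_k>16u_j$, and let $\tau=N$ if there is none. Doob's weak type inequality gives $\PP(\tau<N|\cG_j)\le1/16$. Since $u_{\tau-1}\le16u_j$, orthogonality and \eqref{eq:predictable} yield
\[
\E(u_\tau^2|\cG_j)=u_j^2+\E\Bigl(\sum_{j<k\le\tau}E^1_{k-1}(u_k-u_{k-1})^2\Bigm|\cG_j\Bigr)\le(1+16^2K^2)u_j^2.
\]
By \eqref{eq:reg}, $u_\tau^\gamma\le\Lambda(16u_j)^{\gamma-2}u_\tau^2$. Also $\|f_k\|\le(16u_j)^\gamma$ for $j\le k<\tau$. Hence
\[
\E\Bigl(\max_{j\le k\le\tau}\|f_k-f_j\|\Bigm|\cG_j\Bigr)\lesssim u_j^\gamma.
\]
Apply Theorem~\ref{thm:one}(ii) to the martingales $\mathbf 1_G(f_{k\wedge\tau}-f_j)$, $k\ge j$, with $G\in\cG_j$. We obtain
\[
\E\bigl(\|(f_k-f_{k-1})_{j<k\le\tau}\|_{\Rad}\bigm|\cG_j\bigr)\lesssim u_j^\gamma.
\]
For $k>j$ we have $u_k^{-\gamma}\le K^\gamma u_j^{-\gamma}$, so the contraction principle gives
\[
\E\bigl(\|(b_k)_{j<k\le\tau}\|_{\Rad}\bigm|\cG_j\bigr)\lesssim1.
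\]
Markov's inequality and the bound on $\PP(\tau<N|\cG_j)$ prove \eqref{eq:tail}.

\smallskip\noindent\textit{Step 2: A good-$\lambda$ inequality.}
Put $Z_k=\|(a_jb_j)_{j\le k}\|_{\Rad}$, $Z_{-1}=0$, $\alpha=\max_ka_k$ and $\eta=(B+1+K^\gamma)^{-1}$. The sequence $(Z_k)$ is adapted and nondecreasing. Suppose that $Z_N>2t$ and $\alpha\le\eta t$, and let $j$ be the first index with $Z_j>t$. Then
\[
2t<Z_N\le t+\eta t(1+K^\gamma)+\eta t\|(b_k)_{k>j}\|_{\Rad},
\]
so $\|(b_k)_{k>j}\|_{\Rad}>B$. Summing \eqref{eq:tail} over the possible values of $j$ gives
\[
\PP(Z_N>2t)\le\PP(\alpha>\eta t)+\tfrac18\PP(Z_N>t).
\]
We may assume $\alpha\in L^p$, and then $Z_N\in L^p$ because the $b_k$ are bounded. Integration against $t^{p-1}\,dt$ gives $(2^{-p}-\frac18)\E Z_N^p\le\eta^{-p}\E\alpha^p$. Since $2^{-p}\ge\frac14$, the proof is complete.
\end{proof}

\subsection{A scalar sampling estimate in the other directions}
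We first record a numerical inequality.

\begin{lemma}\label{lem:numerical}
Let $1<p\le2$, $x,y\ge0$, $z>0$ and $z^{\gamma-2}\le\Lambda$. Put $\delta^2=(y-1)^2+(z-1)^2$ with $\delta\ge0$. Then
\[
1+p(x-1)+2(y-1)-\gamma p(z-1)\le x^py^2z^{-\gamma p}+C(1+x^pz^{-\gamma p})\delta^2,
\]
where $C$ depends only on $p$, $\gamma$ and $\Lambda$.
\end{lemma}

\begin{proof}
Let $\delta\le1/2$ and $w=y^2z^{-\gamma p}$. Young's inequality gives $px\le x^pw+(p-1)w^{-1/(p-1)}$. Taylor's formula at $y=z=1$ gives
\[
(p-1)w^{-1/(p-1)}\le p-1-2(y-1)+\gamma p(z-1)+C\delta^2.
\]
Together these prove the assertion.

Let $\delta>1/2$. Then $z\le3\delta$, so $z^\gamma\le9\Lambda\delta^2$ and
\[
x=(xz^{-\gamma})z^\gamma\le9\Lambda(1+x^pz^{-\gamma p})\delta^2.
\]
The other terms on the left add up to at most $(2+\gamma p)\delta\le2(2+\gamma p)\delta^2$.
\end{proof}

Fix a direction $s$, and let $\bn[m]$ denote $\bn$ with its $s$-th entry replaced by $m$. In the next result it is essential that $\rho'$ does not depend on $h$.

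\begin{proposition}[Sampling estimate]\label{prop:sampling}
For every nonnegative adapted array $\rho$ with $\E\rho^*<\infty$, there is a nonnegative adapted array $\rho'$ such that
\begin{equation}\label{eq:cost}
\sum_{m=0}^N\E\max_{\bn:\,n_s=m}\rho'_{\bn}\lesssim\E\rho^*,
\end{equation}
and such that, for $1<p\le2$, every scalar $h\in L^1$ and every $\bn$,
\begin{equation}\label{eq:sampling}
\rho_{\bn}\frac{|h_{\bn}|^p}{u_{\bn}^{\gamma p}}\lesssim_p
E^s_{n_s}\sum_{m=n_s}^N\rho'_{\bn[m]}\frac{|h_{\bn[m]}|^p}{u_{\bn[m]}^{\gamma p}}.
\end{equation}
\end{proposition}

\begin{proof}
Put $v=(\rho^*)^{1/2}$, so that $\rho_{\bn}\le v_{\bn}^2$. Let $\nu_{\bn}=0$ if $n_s=0$, and otherwise
\[
\nu_{\bn}=(v_{\bn}-v_{\bn-e_s})^2+\frac{v_{\bn-e_s}^2}{u_{\bn-e_s}^2}(u_{\bn}-u_{\bn-e_s})^2.
\]
Define the adapted array
\[
\rho'_{\bn}=\begin{cases}\nu_{\bn}+E^s_{n_s}\nu_{\bn+e_s},&n_s<N,\\ \nu_{\bn}+v_{\bn}^2,&n_s=N.\end{cases}
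\]

\smallskip\noindent\textit{Step 1: Proof of \eqref{eq:sampling}.}
Fix all entries except the $s$-th, and write $h_m,u_m,v_m,\nu_m$ for the values at $\bn[m]$. The first three sequences are martingales for $(\cF^s_m)$. Put $G_m=|h_m|^pu_m^{-\gamma p}$.

On the set where $h_{m-1}v_{m-1}\ne0$, apply Lemma~\ref{lem:numerical} with
\[
x=|h_m/h_{m-1}|,\qquad y=v_m/v_{m-1},\qquad z=u_m/u_{m-1}.
\]
This is allowed by \eqref{eq:reg}. We have $E^s_{m-1}x\ge1$ and $E^s_{m-1}y=E^s_{m-1}z=1$. Take conditional expectations and multiply by $G_{m-1}v_{m-1}^2$. Since $v_{m-1}^2\delta^2=\nu_m$, we get
\[
G_{m-1}v_{m-1}^2\le E^s_{m-1}\bigl(G_mv_m^2+C(G_{m-1}+G_m)\nu_m\bigr).
\]
Off that set the left side vanishes, so the inequality holds almost everywhere. Iteration from $m=n_s+1$ to $m=N$ proves \eqref{eq:sampling}.

\smallskip\noindent\textit{Step 2: Proof of \eqref{eq:cost}.}
By \eqref{eq:doob}, $\E(v^*)^2\le4^d\E\rho^*$. Moreover,
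\[
\E\max_{n_s=m}E^s_m\nu_{\bn+e_s}\le\E\max_{n_s=m+1}\nu_{\bn}.
\]
It is therefore enough to bound $\sum_m\E\max_{n_s=m}\nu_{\bn}$. The first term of $\nu_{\bn}$ contributes at most $4^d\E\rho^*$, by \eqref{eq:sigma}.

For the second term, put $\phi=v^*/u$ and $w_m=(D^s_mu)\,E^s_{m-1}\phi$. If $n_s=m\ge1$, then
\[
E_{\bn}w_m\ge|u_{\bn}-u_{\bn-e_s}|\,E_{\bn-e_s}\phi
\ge|u_{\bn}-u_{\bn-e_s}|\,\frac{v_{\bn-e_s}}{u_{\bn-e_s}}.
\]
The last step uses $v^*\ge v_{\bn-e_s}$ and Jensen's inequality for $1/u$. By \eqref{eq:doob}, the second term contributes at most $4^d\sum_m\E w_m^2$.

The factor $E^s_{m-1}\phi$ is predictable, so we may replace $(D^s_mu)^2$ with its decoupled average:
\[
\E w_m^2=\E\bigl[(E^s_{m-1}\phi)^2\,E^s_{m-1}(D^s_mu)^2\bigr]
\le\E\bigl[\phi^2\,E^s_{m-1}(D^s_mu)^2\bigr].
\]
Summing over $m$ and using \eqref{eq:majorant}, we obtain
\[
\sum_m\E w_m^2\le\E\bigl[\phi^2(\sigma_su)^2\bigr]\le K^2\E(v^*)^2\lesssim\E\rho^*.\qedhere
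\]
\end{proof}

\section{Removal of the suprema and proof of Theorem~\ref{thm:key}}\label{sec:key}

For $1\le s\le d$, an \emph{$s$-slice} is a set of indices $\bl=(n_2,\dots,n_d)$ obtained by fixing $n_{s+1},\dots,n_d$ and letting $n_2,\dots,n_s$ vary. A $1$-slice is a single index, and the only $d$-slice is the whole index set. Let $p_0$ be as in Lemma~\ref{lem:diagonal}.

\begin{proposition}\label{prop:slices}
For $1<p<p_0$, every $s$-slice $L$ and every nonnegative adapted array $a$,
\begin{equation}\label{eq:slices}
\E\max_{\bl\in L}Q_{\bl}(a)^p\lesssim_p\E\max_k\max_{\bl\in L}a_{k,\bl}^p.
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $s$, for all $p\in(1,p_0)$ at once. The case $s=1$ is Proposition~\ref{prop:embedding}. Let $s\ge2$. The slice $L$ is the union of the $(s-1)$-slices $L_m=\{\bl\in L:n_s=m\}$.

\smallskip\noindent\textit{Step 1: Sampling inside the Rademacher norm.}
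Suppose that $a^*\in L^p$. Apply Proposition~\ref{prop:sampling} in direction $s$ to $\rho=a^p$, and put $a'=(\rho')^{1/p}$. Let $\Xi$ be given by Lemma~\ref{lem:diagonal} for a separable subspace that contains almost all values of $f$.

Fix $\xi\in\Xi$ and $\bl\in L$. For each $k$, use \eqref{eq:sampling} at $\bn=(k,\bl)$ with $h=\xi_k(\Delta^1_kf)$. Note that
\[
h_{k,\bl[m]}=\xi_k(f_{k,\bl[m]}-f_{k-1,\bl[m]}).
\]
The conditional expectation $E^s_{n_s}$ is the same for all $k$. We sum over $k$ and apply the upper bound in \eqref{eq:diagonal} for each $m$. This gives
\[
\sum_k\Bigl|\xi_k\Bigl(a_{k,\bl}\frac{f_{k,\bl}-f_{k-1,\bl}}{u_{k,\bl}^\gamma}\Bigr)\Bigr|^p
\lesssim_pE^s_{n_s}\sum_{m=n_s}^NQ_{\bl[m]}(a')^p.
\]
Take the supremum over the countable set $\Xi$ and use the lower bound in \eqref{eq:diagonal}. We obtain
\begin{equation}\label{eq:pointwise}
\max_{\bl\in L}Q_{\bl}(a)^p\lesssim_p\max_{0\le j\le N}E^s_jY,
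\qquad Y=\sum_{m=0}^N\max_{\bl\in L_m}Q_{\bl}(a')^p.
\end{equation}

\smallskip\noindent\textit{Step 2: A weak type estimate.}
The induction hypothesis and \eqref{eq:cost} give
\[
\E Y\lesssim_p\sum_{m=0}^N\E\max_{n_s=m}\rho'_{\bn}\lesssim\E(a^*)^p.
\]
The maximal function on the right of \eqref{eq:pointwise} has one parameter. Doob's weak type inequality therefore yields
\begin{equation}\label{eq:weak}
\PP\Bigl(\max_{\bl\in L}Q_{\bl}(a)>t\Bigr)\lesssim_pt^{-p}\E(a^*)^p,\qquad t>0.
\end{equation}

\smallskip\noindent\textit{Step 3: Interpolation.}
For scalar $v\in L^1$ define
\[
\mathcal Tv=\max_{\bl\in L}Q_{\bl}\bigl((E_{\bn}|v|)_{\bn}\bigr).
\]
This operator is sublinear and does not depend on $p$. By \eqref{eq:weak} and \eqref{eq:doob}, it is of weak type $(p,p)$ for every $p\in(1,p_0)$. By the Marcinkiewicz theorem it is bounded on $L^p$ for every such $p$.

Given $a$, take $v=\max_k\max_{\bl\in L}a_{k,\bl}$, which we may assume to be in $L^p$. Then $a_{k,\bl}\le E_{k,\bl}v$ for $\bl\in L$. Hence $\max_{\bl\in L}Q_{\bl}(a)\le\mathcal Tv$, and \eqref{eq:slices} follows.
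\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Fix $p\in(1,p_0)$ and put $a_{\bn}=u_{\bn}^{2/p}$. Since $\gamma>2/p$, the contraction principle gives
\[
\bigl\|(f_{k,\bl}-f_{k-1,\bl})_k\bigr\|_{\Rad}\le(u^*)^{\gamma-2/p}Q_{\bl}(a).
\]
Recall that $\gamma q=2$. H\"older's inequality, Proposition~\ref{prop:slices} with $s=d$, and Lemma~\ref{lem:majorant} now give
\begin{align*}
\E\max_{\bl}\bigl\|(f_{k,\bl}-f_{k-1,\bl})_k\bigr\|_{\Rad}^q
&\le\bigl(\E(u^*)^2\bigr)^{1-q/p}\Bigl(\E\max_{\bl}Q_{\bl}(a)^p\Bigr)^{q/p}\\
&\lesssim\E(u^*)^2\lesssim\E(f^*)^q.\qedhere
\end{align*}
\end{proof}

\section{Proof of Corollary~\ref{cor:main}}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Theorem~\ref{thm:main} shows that (i) implies (ii). Since $S(T_\theta f)=Sf$, (ii) implies (iii). If (iii) holds, take $\cF^s_k=\cF$ for all $s\ge2$ and all $k$. The converse part of Theorem~\ref{thm:one} then gives (i).

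It remains to prove \eqref{eq:multidec}. For an $X$-valued function $g$ of $x^s$, put
\[
J_sg(x^s,y^s)=\Delta^s_0g+\sum_{k=1}^N\Delta^s_kg(x^s_1,\dots,x^s_{k-1},y^s_k).
\]
In the filtration generated by the pairs $(x^s_k,y^s_k)$, the terms of this sum are tangent to the differences of $g$. For fixed $x^s$ they are independent and have mean zero. By symmetrization and L\'evy's inequality, the expected maximal norm of the partial sums is comparable to $\E\|J_sg\|$. Theorem~\ref{thm:one} therefore gives
\[
\E\|J_sg\|\simeq_X\E g^*\simeq_X\E\,\E_\varepsilon\|T^s_\varepsilon g\|.
\]
The two outer expressions contain no supremum, and operators in different directions act on different variables. By Fubini's theorem we can apply their equivalence in each direction in turn:
\[
\E\|J_1\cdots J_df\|\simeq_{d,X}\E\,\E_\varepsilon\|T_\varepsilon f\|.
\]
The left side is the right side of \eqref{eq:multidec}. The right side is comparable to $\E f^*$ by \eqref{eq:chain}.
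\end{proof}

\section{Conjugate functions on the polydisc}

We transfer Theorem~\ref{thm:main} to the polydisc by a random walk. Conjugation then becomes, to first order, a rotation of the last coordinate of each martingale difference. This is a discrete form of the Brownian arguments in \cite{BGS,Garling}.

Let $\eta_1,\eta_2,\dots$ be independent and uniformly distributed on $\T$. For $0<\delta<1$ put
\[
z_0=0,\qquad z_k=z_{k-1}+w_k,\qquad w_k=\delta(1-|z_{k-1}|)\eta_k.
\]
This is a martingale in the open disc, so it converges almost surely and $\sum_k\E|w_k|^2\le1$. Since $w_k\to0$, the limit lies on $\T$. By rotation invariance it is uniformly distributed. If $g$ is harmonic in the disc, then $(g(z_k))$ is a martingale by the mean value property. Define
\[
W_{\delta,N}g=\varepsilon_0g(0)+\sum_{k=1}^N\varepsilon_k\bigl(g(z_k)-g(z_{k-1})\bigr).
\]
The quantity $\E\|W_{\delta,N}g\|$, averaged over both the walk and the signs, is nondecreasing in $N$.

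\begin{lemma}\label{lem:walk}
Let $X$ be $\operatorname{UMD}$, and let $H$ be the conjugation operator on $\T$. Every $X$-valued trigonometric polynomial $g$ on $\T$ satisfies
\[
\|g\|_1+\|Hg\|_1\lesssim_X\liminf_{\delta\to0}\ \sup_N\E\|W_{\delta,N}g\|.
\]
\end{lemma}

\begin{proof}
We have $\|g\|_1=\lim_N\E\|g(z_N)\|$, so the bound for $g$ follows from Theorem~\ref{thm:one}(ii).

The harmonic extensions satisfy $Hg(0)=0$, $\partial Hg=-i\partial g$ and $\bar\partial Hg=i\bar\partial g$. Taylor's formula gives
\[
Hg(z_k)-Hg(z_{k-1})=b_k+r_k,\qquad b_k=g(z_{k-1}-iw_k)-g(z_{k-1}),
\]
where $\|r_k\|\le C_g|w_k|^2\le C_g\delta|w_k|$.

Since $-i\eta_k$ has the same law as $\eta_k$, the sequence $(b_k)$ is tangent to the differences of $(g(z_k))$. Theorem~\ref{thm:one} gives
\[
\E\Bigl\|\sum_{k=1}^Nb_k\Bigr\|\lesssim_X\E\|W_{\delta,N}g\|.
\]
The $r_k$ are martingale differences with values in the finite-dimensional span of the coefficients of $g$. Orthogonality in an equivalent Hilbert norm gives $\E\|\sum_{k\le N}r_k\|\le C'_g\delta$, where $C'_g$ is independent of $N$ and $\delta$. Letting $N\to\infty$, we obtain
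\[
\|Hg\|_1\le C_X\sup_N\E\|W_{\delta,N}g\|+C'_g\delta.
\]
Now let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polydisc}]
\textit{Step 1: From conjugate functions to a martingale.}
Take independent walks $(z^s_k)$, with step parameters $\delta_s$, and independent signs. Let $W^s$ denote $W_{\delta_s,N_s}$ acting in the $s$-th variable.

Apply Lemma~\ref{lem:walk} in the first variable and integrate in the others. Fatou's lemma and monotone convergence give
\[
\|H_Af\|_1\lesssim\sup_{\delta_1,N_1}\E\|W^1H_{A\setminus\{1\}}f\|_{L^1(\T^{d-1};X)}.
\]
For each outcome of the first walk and its signs, $W^1f$ is a trigonometric polynomial in the remaining variables. Also $W^1$ commutes with $H_s$ for $s\ne1$. We may therefore repeat the argument, which gives
\[
\|H_Af\|_1\lesssim\sup_{\delta_1,\dots,\delta_d}\ \sup_{N_1,\dots,N_d}\E\|W^1\cdots W^df\|.
\]
By monotonicity we may take all $N_s$ equal to one number $N$.

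Write $z_{\bn}=(z^1_{n_1},\dots,z^d_{n_d})$ and $F=f(z^1_N,\dots,z^d_N)$. For the commuting filtrations of the product of the walks, $F_{\bn}=f(z_{\bn})$ and $T_\varepsilon F=W^1\cdots W^df$. Theorem~\ref{thm:main} gives
\[
\E\|W^1\cdots W^df\|\le\E SF\lesssim\E F^*.
\]

\smallskip\noindent\textit{Step 2: From the martingale to the nontangential maximal function.}
The Poisson kernel at $z$ is at least $(4(1-|z|))^{-1}$ on $I_z$, and $I_z$ has normalized measure at least $(1-|z|)/\pi$. Thus $I_z$ has harmonic measure at least $1/(4\pi)$ at $z$.

Fix $t>0$, and let $\varphi$ be the Poisson extension of the indicator of $O_t=\{\cN f>t\}$. If $\|f(z)\|>t$, then $I_{z_1}\times\dots\times I_{z_d}\subseteq O_t$, so $\varphi(z)\ge(4\pi)^{-d}$. The array $(\varphi(z_{\bn}))$ is a martingale with values in $[0,1]$ and mean $|O_t|$. By \eqref{eq:doob},
\[
\PP(F^*>t)\le(4\pi)^{2d}\,\E\max_{\bn}\varphi(z_{\bn})^2\le(4\pi)^{2d}4^d\,|O_t|.
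\]
Integration in $t$ gives $\E F^*\lesssim_d\|\cN f\|_1$. Together with Step~1, this proves $\|H_Af\|_1\lesssim\|\cN f\|_1$ for every $A$.

\smallskip\noindent\textit{Step 3: The opposite bound.}
This part is classical and holds in every Banach space. Let $M_s$ denote averaging in the $s$-th variable. The projections onto $\{n_s\ge0\}$ and $\{n_s<0\}$ are
\[
\tfrac12(I+iH_s+M_s)\qquad\text{and}\qquad\tfrac12(I-iH_s-M_s).
\]
They split $f$ into $2^d$ polynomials $g$, each with $\|g\|_1\le\sum_A\|H_Af\|_1$.

Each $g$ is holomorphic or antiholomorphic in each variable. Hence $\|g\|^{1/2}$ is separately subharmonic, and is dominated by the Poisson extension of its boundary values. The scalar operator $\cN$ is bounded on $L^2(\T^d)$, so $\|\cN g\|_1\lesssim_d\|g\|_1$. Summing over the $2^d$ pieces completes the proof of \eqref{eq:polydisc}.

Finally, suppose that \eqref{eq:polydisc} holds in a Banach space $X$. Applied to polynomials in the first variable, it gives $\|Hg\|_1\lesssim\|\cN g\|_1$ on $\T$. By Blasco's theorem~\cite{Blasco}, $X$ is UMD.
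\end{proof}

\begin{thebibliography}{99}

\bibitem{Blasco} O.~Blasco, \emph{Hardy spaces of vector-valued functions: duality}, Trans. Amer. Math. Soc. \textbf{308} (1988), 495--507.

\bibitem{Brossard} J.~Brossard, \emph{R\'egularit\'e des martingales \`a deux indices et in\'egalit\'es de normes}, in: Processus al\'eatoires \`a deux indices, Lecture Notes in Math. 863, Springer, 1981.

\bibitem{Burkholder} D.~L.~Burkholder, \emph{A geometrical characterization of Banach spaces in which martingale difference sequences are unconditional}, Ann. Probab. \textbf{9} (1981), 997--1011.

\bibitem{BGS} D.~L.~Burkholder, R.~F.~Gundy and M.~L.~Silverstein, \emph{A maximal function characterization of the class $H^p$}, Trans. Amer. Math. Soc. \textbf{157} (1971), 137--153.

\bibitem{Cairoli} R.~Cairoli, \emph{Une in\'egalit\'e pour martingales \`a indices multiples et ses applications}, S\'eminaire de Probabilit\'es IV, Springer, 1970, 1--27.

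\bibitem{CW} R.~Cairoli and J.~B.~Walsh, \emph{Stochastic integrals in the plane}, Acta Math. \textbf{134} (1975), 111--183.

\bibitem{CH} D.~Chen and G.~Hong, \emph{Vector-valued partial sums on unbounded Vilenkin systems}, arXiv:2609.22714.

\bibitem{Davis} B.~Davis, \emph{On the integrability of the martingale square function}, Israel J. Math. \textbf{8} (1970), 187--190.

\bibitem{DJT} J.~Diestel, H.~Jarchow and A.~Tonge, \emph{Absolutely Summing Operators}, Cambridge University Press, 1995.

\bibitem{Garling} D.~J.~H.~Garling, \emph{Brownian motion and UMD-spaces}, in: Probability and Banach Spaces, Lecture Notes in Math. 1221, Springer, 1986, 36--49.

\bibitem{GS} R.~F.~Gundy and E.~M.~Stein, \emph{$H^p$ theory for the poly-disc}, Proc. Nat. Acad. Sci. U.S.A. \textbf{76} (1979), 1026--1029.

\bibitem{HNVW1} T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis, \emph{Analysis in Banach Spaces, Volume I}, Springer, 2016.

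\bibitem{HNVW2} T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis, \emph{Analysis in Banach Spaces, Volume II}, Springer, 2017.

\bibitem{HV} T.~Hyt\"onen and M.~Veraar, \emph{$R$-boundedness of smooth operator-valued functions}, Integral Equations Operator Theory \textbf{63} (2009), 373--402.

\bibitem{McConnell} T.~R.~McConnell, \emph{Decoupling and stochastic integration in UMD Banach spaces}, Probab. Math. Statist. \textbf{10} (1989), 283--295.

\bibitem{Merryfield} K.~G.~Merryfield, \emph{On the area integral, Carleson measures and $H^p$ in the polydisc}, Indiana Univ. Math. J. \textbf{34} (1985), 663--685.

\bibitem{Metraux} C.~M\'etraux, \emph{Quelques in\'egalit\'es pour martingales \`a param\`etre bidimensionnel}, S\'eminaire de Probabilit\'es XII, Springer, 1978, 170--179.

\bibitem{Pisier} G.~Pisier, \emph{Martingales in Banach Spaces}, Cambridge University Press, 2016.

\bibitem{Rey} G.~Rey, \emph{Merryfield's inequality for multiparameter martingales}, arXiv:2506.02974.

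\bibitem{RdF} J.~L.~Rubio de Francia, \emph{Factorization theory and $A_p$ weights}, Amer. J. Math. \textbf{106} (1984), 533--547.

\bibitem{Rz1} M.~Rzeszut, \emph{Some remarks on Davis inequality for biparameter filtrations}, arXiv:2509.23351.

\bibitem{Rz2} M.~Rzeszut, \emph{One-sided Davis inequality for (F4) filtrations}, arXiv:2511.08712.

\bibitem{Weisz} F.~Weisz, \emph{Martingale Hardy Spaces and their Applications in Fourier Analysis}, Lecture Notes in Math. 1568, Springer, 1994.

\bibitem{Yar} I.~S.~Yaroslavtsev, \emph{Local characteristics and tangency of vector-valued martingales}, Probab. Surv. \textbf{17} (2020), 545--676.

\end{thebibliography}

\end{document}
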